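\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\imf}{\textsc{Max-IMF}}
\newcommand{\card}{\textsc{Card-IMF}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Approximation Algorithms for Integer Multicommodity Flow on Trees:\\
Factor 2 for Arbitrary Profits and Below 2 for Unit Profits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Choosing which connections to admit into a network of limited capacity is a basic packing problem, and it is APX-hard already on trees. In the \textsc{Integer Multicommodity Flow Problem} on a tree, the edges have integer capacities, and each request offers a profit for one unit of capacity along a path. We look for a most profitable set of requests that fits.

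For unit profits, Garg, Vazirani and Yannakakis gave a $2$-approximation algorithm in the 1990s. It has been open whether this factor can be reached for arbitrary profits, where the best known bound is $11/4$, and whether it can be beaten for unit profits. We answer both questions positively. We give a $2$-approximation algorithm for arbitrary profits and a $1.995$-approximation algorithm for unit profits. Both algorithms are deterministic, and both guarantees hold against the natural linear programming relaxation.
\end{abstract}

\section{Introduction}
In this paper, we study the packing of paths into a tree with edge capacities. If the tree is a path, this is a minimum cost flow problem. If it is a star, this is a $b$-matching problem. A general tree combines the two structures, and the problem becomes hard to approximate. It is also a building block for unsplittable flow on trees, where several algorithms round the demands to equal sizes and inherit the factor of the unit demand case.

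\subsection{Preliminaries}
A polynomial-time algorithm for a maximization problem is an \emph{$\alpha$-approximation algorithm} if it always earns at least a $1/\alpha$ fraction of the optimum. The \emph{integrality gap} of a linear programming relaxation is the supremum, over all instances, of the fractional optimum divided by the integral optimum. For a vector $y$ and a set $S$, we write $y(S)=\sum_{i\in S}y_i$. The symmetric difference of two sets is denoted by $\sd$.

\subsection{Notations}
Table~\ref{tab:notation} lists the symbols that recur in the paper.

\begin{table}[ht]
\centering
\begin{tabular}{|c|l|}
\hline
\textbf{Symbol} & \textbf{Meaning}\\
\hline
$c_e$ & Capacity of the edge $e$.\\
$I_i,\ w_i$ & Path and profit of request $i$.\\
$a_i,\ L_i^1,\ L_i^2$ & Highest vertex of $I_i$, and the two parts into which it cuts $I_i$.\\
$\gamma_i,\ \Gamma$ & Gain of request $i$, and the sum of all gains.\\
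$\lp$ & Optimal value of the linear programming relaxation.\\
\hline
\end{tabular}
\caption{Frequently used symbols}
\label{tab:notation}
\end{table}

\subsection{Problem definition and motivation}
\noindent{\imf} (\textsc{Integer Multicommodity Flow Problem on Trees})\\
\textsf{Input:} A tree $T=(V,E)$ with integer capacities $c_e\ge0$, and requests $(s_i,t_i,w_i)$ for $i=1,\ldots,k$. Here $s_i\neq t_i$ are vertices, $I_i$ is the path joining them, and $w_i\ge0$ is an integer.\\
\textsf{Output:} A \emph{feasible} set $S$ of requests, \emph{i.e.}, one with $|\{i\in S:e\in I_i\}|\le c_e$ for every edge $e$.\\
\textsf{Objective:} Maximizing $w(S)$.

\medskip
\noindent{\card} (\textsc{Cardinality Version}) is the case in which $w_i=1$ for all $i$.

\medskip
One may think of $c_e$ as the number of channels on a link of a hierarchical network, and of a request as a call that occupies one channel on each link of its route.

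The problem is often stated so that a request may be routed several times, with or without an integer upper bound. Our results cover this form too. Solve its linear relaxation, route the integer part of every variable, and reduce the capacities accordingly. The nonzero fractional parts form a fractional solution of an instance of the problem above, to which our algorithms apply.

\subsection{Related work}
Garg, Vazirani and Yannakakis~\cite{GVY} proved that {\card} is APX-hard and gave a primal-dual $2$-approximation algorithm, which handles the requests from the leaves towards the root. To the best of our knowledge, this factor has not been improved for general trees and capacities.

For arbitrary profits, Cheriyan, Jord\'an and Ravi~\cite{CJR} showed how to round a half-integral solution at a loss of $3/2$. Chekuri, Mydlarz and Shepherd~\cite{CMS} obtained the first constant factor for {\imf}. They proved that requests which put a load of at most $rc_e$ on each edge can be split into $4r$ feasible sets, and deduced that the integrality gap is at most $4$. K\"onemann, Parekh and Pritchard~\cite{KPP} used iterated relaxation to find a set of profit at least $\lp$ that exceeds each capacity by at most $2$. From this they derived a factor of $1+O(1/c_{\min})$, where $c_{\min}$ is the smallest capacity. Recently, Harb~\cite{Harb} combined their rounding with a theorem that splits a load of $4c_e+2$ into eleven feasible sets. This lowers the bound on the gap to $11/4$. The best lower bound we know of is $3/2$.

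The thesis of Pal~\cite{Pal}, based in part on Elbassioni et al.~\cite{EGGKNP}, treats requests with arbitrary demands and uses the unit demand case as a black box. Two of its ideas have analogues in our algorithms. The first is to visit the requests in bottom-up order of their highest vertices, and to judge each request by just two quantities: the loads of a \emph{critical edge} on either side of that vertex. The second is to divide a fractional solution into \emph{rounds} and keep the best round.

\subsection{Our contributions}
\subsubsection*{Linear Programming formulation for Max-IMF}
We compare our solutions with the following relaxation.
\begin{align*}
\textbf{maximize}\quad & \sum_{i=1}^k w_ix_i && \textbf{(IMF-LP)}\\
\textbf{such that}\quad & \sum_{i:e\in I_i}x_i\le c_e && \forall e\in E\\
& 0\le x_i\le 1 && \forall i\in\{1,\ldots,k\}
\end{align*}

\subsubsection*{Prices and rounds}
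We use a bottom-up order and a two-sided test, as does~\cite{Pal}, but we test a \emph{price} rather than the load of a critical edge. The price of one side of a request is the weight that must be given up to make room for it, in an auxiliary problem where the two sides of every request are packed separately. The profit in excess of the two prices is the \emph{gain} of the request. We show that the total gain is at least $\lp/2$, and that a top-down pass collects all of it.

Gains of this kind come from the local ratio method~\cite{BBFNS,PS}. The closest argument we know is that of Garg, Jordan and Svensson~\cite{GJS} for weighted matroid intersection in the streaming model. They give each element one weight in each matroid and recover a solution from a matroid kernel in the sense of Fleiner~\cite{Fleiner}. We follow this plan at every vertex of the tree. In our setting the two sides are flow problems whose value depends on all the lower requests, and they are also constrained by the requests chosen higher up. We handle them with a substitutes property of network flows, of the kind studied in~\cite{GP}, and with deferred acceptance~\cite{GS,KC}.

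The analysis leaves a surplus of $\sum_i\gamma_ix_i$. It is small only if the gains fall on requests with small fractional values. For unit profits we remove such requests in rounds. A count of the support of an extreme point, in the tradition of~\cite{Jain,KPP}, shows that one of the first seven rounds has a substantial surplus.

\subsubsection*{Our results}
\begin{itemize}
\item We give a $2$-approximation algorithm for {\imf}. The integrality gap of (IMF-LP) is at most $2$, which improves on the bound $11/4$ of~\cite{Harb} (Theorem~\ref{thm:main}).
\item We give a $\frac{375}{188}$-approximation algorithm for {\card}, again relative to (IMF-LP). Since $\frac{375}{188}<1.995$, this improves on the factor $2$ of~\cite{GVY} (Theorem~\ref{thm:card}).
\item Requests with load at most $rc_e$ on each edge have a fractional partition into $2r-1$ feasible sets (Corollary~\ref{cor:convex}).
\end{itemize}

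\subsection{Organization of the paper}
Section~\ref{sec:max} contains the algorithm for arbitrary profits and its consequences. Section~\ref{sec:card} uses that algorithm as a subroutine for unit profits. Section~\ref{sec:open} lists the questions that remain.

\section{The Max-IMF Problem}
\label{sec:max}

\subsection{Preliminaries}
\label{sec:pre}
We discard the requests that use an edge of capacity $0$, so every request is feasible by itself. We root $T$ and move each end of each request to a new leaf, attached to the old end by an edge of capacity $1$. We then expand every vertex with more than two children into a binary tree whose new edges have capacity $k$. The new constraints follow from $0\le x\le1$, so neither the feasible sets nor (IMF-LP) change.

\begin{definition}
A \emph{leg} is a path from a vertex, its \emph{bottom}, to a proper ancestor, its \emph{top}. A \emph{branch} at a vertex $v$ consists of the edge from $v$ to a child together with the subtree of that child. A leg contained in a branch at $v$ is a \emph{top leg} of the branch if its top is $v$.
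\end{definition}

\begin{definition}
The \emph{apex} $a_i$ of request $i$ is the least common ancestor of $s_i$ and $t_i$. The two branches at $a_i$ are numbered $1$ and $2$, and $L_i^\sigma$ denotes the leg formed by $I_i$ in branch $\sigma$.
\end{definition}

Legs of different requests are regarded as different even if they coincide as paths. For a set $A$ of legs, $l_e(A)$ is the number of its members that contain $e$. The set is \emph{feasible} if $l_e(A)\le c_e$ for all $e$. The incidence matrix of edges and legs is a network matrix, and hence totally unimodular~\cite[Chapter 19]{Schrijver}. This gives the only outside result needed for our two theorems.

\begin{fact}
\label{fact:tu}
Given integer capacities and legs with rational weights $u$, a feasible set of maximum weight can be found in polynomial time. Its weight equals the maximum of $\sum_Lu(L)z_L$ over all \emph{fractional packings}, that is, vectors $z$ with $0\le z\le1$ and $\sum_{L\ni e}z_L\le c_e$ for all $e$.
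\end{fact}

We number the requests by nonincreasing depth of their apexes, keeping requests with the same apex consecutive. The requests with a given apex form a \emph{block}.

\begin{observation}
\label{obs:order}
Let $B$ be a block with apex $v$, and fix a branch at $v$.
\begin{enumerate}
\item[(a)] A leg of a request in an earlier block is either edge-disjoint from the branch, or lies in the branch and is not a top leg.
\item[(b)] The path of a request in a later block is either edge-disjoint from the branch, or meets it in a top leg. We call this leg the \emph{trace} of the request.
\end{enumerate}
\end{observation}

Indeed, the apex of an earlier block is neither $v$ nor an ancestor of $v$, and the apex of a later block lies outside the subtree of $v$.

The next lemma moves one top leg from a feasible set to another, without taking any other top leg out of the first set.

\begin{lemma}
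\label{lem:exchange}
Let $A$ and $A'$ be feasible sets of legs in a branch at $v$, and let $L\in A\setminus A'$ be a top leg. There is a set $P\subseteq A\sd A'$ such that $L$ is the only top leg in $P\cap A$, and both $A\sd P$ and $A'\sd P$ are feasible.
\end{lemma}
\begin{proof}
We build a directed multigraph on the vertices of the branch. Each leg of $A\setminus A'$ gives an arc from its bottom to its top. Each leg of $A'\setminus A$ gives an arc from its top to its bottom. For an edge $e$, let $d_e=l_e(A)-l_e(A')$. We add $|d_e|$ \emph{tree arcs} parallel to $e$, directed downwards if $d_e>0$ and upwards if $d_e<0$.

For every edge $e$, equally many arcs enter and leave the subtree below $e$. It follows that each vertex has equal in-degree and out-degree. Hence the arc of $L$ lies on a simple directed cycle. Let $P$ be the set of legs whose arcs are on this cycle. The arc of a top leg of $A\setminus A'$ enters $v$, and the cycle enters $v$ only once. So $L$ is the only top leg in $P\cap A$.

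The cycle also enters and leaves the subtree below $e$ equally often. Thus $l_e(P\cap A)-l_e(P\cap A')$ is the number of downward tree arcs of $e$ on the cycle minus the number of upward ones. This number lies between $0$ and $d_e$. Therefore $l_e(A\sd P)$ and $l_e(A'\sd P)$ both lie between $l_e(A)$ and $l_e(A')$, and are at most $c_e$.
\end{proof}

The exchange only moves legs between the two sets. So for any weights $u$,
\begin{equation}
\label{eq:sum}
u(A\sd P)+u(A'\sd P)=u(A)+u(A').
\end{equation}

\subsection{A 2-approximation algorithm for arbitrary profits}
The algorithm makes two passes. The first assigns weights to the legs, and the second selects the requests.

\subsubsection{The bottom-up pass}
We process $i=1,\ldots,k$ in order. When we reach $i$, the legs of requests $1,\ldots,i-1$ already have weights $u$. For $\sigma\in\{1,2\}$, consider those among them that lie in branch $\sigma$ at $a_i$. Let $M_i^\sigma$ be the largest weight of a feasible set of these legs. Let $\widehat M_i^\sigma$ be the largest weight of such a set that remains feasible when $L_i^\sigma$ is added. We define the \emph{prices}, the \emph{gain} and the new weights by
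\[
\pi_i^\sigma=M_i^\sigma-\widehat M_i^\sigma,\qquad
\gamma_i=\max\{0,\ w_i-\pi_i^1-\pi_i^2\},\qquad
u(L_i^\sigma)=\pi_i^\sigma+\gamma_i .
\]
All these numbers are nonnegative integers, and $\gamma_i\le w_i$. The definitions give
\begin{equation}
\label{eq:legs}
u(L_i^1)+u(L_i^2)\ge w_i+\gamma_i,\qquad\text{with equality if }\gamma_i>0 .
\end{equation}
Once $L_i^\sigma$ is available, the best feasible set in branch $\sigma$ has weight
\begin{equation}
\label{eq:step}
\max\{M_i^\sigma,\ \widehat M_i^\sigma+u(L_i^\sigma)\}=M_i^\sigma+\gamma_i .
\end{equation}

Let $\Gamma=\sum_i\gamma_i$. For a feasible set $S\subseteq\{i+1,\ldots,k\}$, let $\Phi_i(S)$ be the largest weight of a set of legs of requests $1,\ldots,i$ that fits into the capacity left unused by $S$. In particular, $\Phi_0(S)=0$.

\begin{lemma}
\label{lem:upper}
We have $\Phi_k(\emptyset)=2\Gamma$. Moreover, every feasible solution $x$ of \emph{(IMF-LP)} satisfies
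\[
\sum_i(w_i+\gamma_i)x_i\le2\Gamma .
\]
\end{lemma}
\begin{proof}
By Observation~\ref{obs:order}, the legs of requests $1,\ldots,i$ fall into three groups: those in branch $1$ at $a_i$, those in branch $2$, and those edge-disjoint from both. Different groups share no edge, so they can be optimized separately. By~\eqref{eq:step}, request $i$ raises the optimum of each of the first two groups by $\gamma_i$. Hence $\Phi_i(\emptyset)=\Phi_{i-1}(\emptyset)+2\gamma_i$, which proves the first claim.

Giving both legs of each request $i$ the value $x_i$ yields a fractional packing. Its weight is at least $\sum_i(w_i+\gamma_i)x_i$ by~\eqref{eq:legs}, and at most $\Phi_k(\emptyset)$ by Fact~\ref{fact:tu}.
\end{proof}

\subsubsection{The top-down pass}
We now visit the blocks from last to first. Fix a block $B=\{h+1,\ldots,i\}$ with apex $v$, and let $S\subseteq\{i+1,\ldots,k\}$ be the feasible set selected so far.

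Let $D\subseteq B$ and $\sigma\in\{1,2\}$. A set of legs in branch $\sigma$ at $v$ is a \emph{candidate for $D$} if its legs belong to requests in $\{1,\ldots,h\}\cup D$, and it is feasible together with the traces of $S$. Let $V_\sigma(D)$ be the largest weight of a candidate for $D$.

To break ties, number the $2k$ legs and let $\tilde u$ be obtained from $u$ by adding $2^{-t}$ to the weight of the $t$-th leg. Different sets have different $\tilde u$-weights, and the additions sum to less than $1$. So there is a unique candidate $A_\sigma(D)$ of largest $\tilde u$-weight, and its $u$-weight is $V_\sigma(D)$. Traces have weight $0$ under both $u$ and $\tilde u$. The requests that branch $\sigma$ \emph{chooses} from $D$ are
\[
C_\sigma(D)=\{j\in D: L_j^\sigma\in A_\sigma(D)\}.
\]

We first show that withholding requests from a branch costs no more than their gains. This holds for every $S$, although the gains were computed without knowing $S$.

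\begin{lemma}
\label{lem:loss}
For every $D\subseteq B$, we have $V_\sigma(D)\ge V_\sigma(B)-\gamma(B\setminus D)$.
\end{lemma}
\begin{proof}
Add the members of $B\setminus D$ to $D$ in increasing order. It is enough to prove that
\[
V_\sigma(D\cup\{j\})\le V_\sigma(D)+\gamma_j
\qquad\text{whenever } j\in B\setminus D\text{ and }\{h+1,\ldots,j-1\}\subseteq D .
\]
Let $A$ consist of $A_\sigma(D\cup\{j\})$ and the traces of $S$ in the branch. If $L_j^\sigma\notin A$, the inequality is clear. Otherwise, let $A'$ be a feasible set of legs of requests $1,\ldots,j-1$ in the branch with $u(A')=M_j^\sigma$. Apply Lemma~\ref{lem:exchange} to $A$, $A'$ and $L_j^\sigma$ to get $P$.

The traces are top legs, so none of them is in $P$. Thus $A\sd P$ contains all the traces. It does not contain $L_j^\sigma$, and the legs it receives from $A'$ belong to requests in $\{1,\ldots,h\}\cup D$. After removing the traces it is a candidate for $D$, and so $u(A\sd P)\le V_\sigma(D)$.

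The set $A'\sd P$ receives $L_j^\sigma$ and some legs that are not top legs. The latter belong to requests $1,\ldots,h$. So $A'\sd P$ is a feasible set of legs of requests $1,\ldots,j$, and~\eqref{eq:step} gives $u(A'\sd P)\le M_j^\sigma+\gamma_j$. By~\eqref{eq:sum},
\[
V_\sigma(D\cup\{j\})+M_j^\sigma\le V_\sigma(D)+M_j^\sigma+\gamma_j . \qedhere
\]
\end{proof}

Next, a chosen request stays chosen when other requests are withheld.

\begin{lemma}
\label{lem:subst}
If $D'\subseteq D\subseteq B$, then $C_\sigma(D)\cap D'\subseteq C_\sigma(D')$.
\end{lemma}
\begin{proof}
Suppose that $j\in C_\sigma(D)\cap D'$ and $j\notin C_\sigma(D')$. Let $A$ and $A'$ be $A_\sigma(D)$ and $A_\sigma(D')$ respectively, each with the traces of $S$ added. Apply Lemma~\ref{lem:exchange} with $L=L_j^\sigma$ to get $P$. The traces lie in both sets, so they do not move. Apart from the traces, $A\sd P$ is a candidate for $D$. Likewise $A'\sd P$ is a candidate for $D'$, because the only top leg it receives is $L_j^\sigma$ and $j\in D'$. Since $P\ne\emptyset$, uniqueness gives $\tilde u(A\sd P)<\tilde u(A)$ and $\tilde u(A'\sd P)<\tilde u(A')$. This contradicts~\eqref{eq:sum}.
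\end{proof}

We can now make the two branches agree. Let $B^+=\{j\in B:\gamma_j>0\}$.

\begin{lemma}
\label{lem:stable}
We can find in polynomial time sets $X,D_1,D_2$ with $D_1\cup D_2=B^+$, $D_1\cap D_2=X$ and $C_1(D_1)=C_2(D_2)=X$.
\end{lemma}
\begin{proof}
We use deferred acceptance. Start with $Z=\emptyset$ and repeat the following steps.
\begin{enumerate}
\item Let $X=C_1(B^+\setminus Z)$.
\item If $X\subseteq C_2(X\cup Z)$, stop.
\item Otherwise, add one request $j\in X\setminus C_2(X\cup Z)$ to $Z$.
\end{enumerate}
The set $Z$ grows in Step 3, so there are at most $|B|+1$ iterations.

We claim that $Z\cap C_2(X\cup Z)=\emptyset$ whenever Step 2 is reached. This is true in the first iteration. Suppose it holds for $X,Z$, and let $X'$ and $Z'=Z\cup\{j\}$ be the sets of the next iteration. Lemma~\ref{lem:subst} for branch $1$ gives $X\setminus\{j\}\subseteq X'$. Hence
\[
Z'\subseteq X\cup Z\subseteq X'\cup Z' .
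\]
No member of $Z'$ is in $C_2(X\cup Z)$. By Lemma~\ref{lem:subst} for branch $2$, none is in $C_2(X'\cup Z')$ either. This proves the claim.

When the procedure stops, the claim and Step 2 give $C_2(X\cup Z)=X$. We take $D_1=B^+\setminus Z$ and $D_2=X\cup Z$.
\end{proof}

The algorithm adds $X$ to $S$ and moves to the preceding block.

\begin{lemma}
\label{lem:block}
The set $S\cup X$ is feasible, and $w(X)+\Phi_h(S\cup X)\ge\Phi_i(S)-\gamma(B)$.
\end{lemma}
\begin{proof}
As in Lemma~\ref{lem:upper}, the three groups of legs can be optimized separately. So
\[
\Phi_i(S)=u(A_0)+V_1(B)+V_2(B),
\]
where $A_0$ is a best set among the legs of requests $1,\ldots,h$ that are edge-disjoint from both branches. The set $A=A_0\cup A_1(D_1)\cup A_2(D_2)$ fits into the capacity left by $S$. By Lemma~\ref{lem:stable}, it contains both legs of every request in $X$, and no leg of a request in $B\setminus X$. Hence $S\cup X$ is feasible, and the other legs of $A$ fit into the capacity left by $S\cup X$.

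Since $X\subseteq B^+$, the legs of $X$ weigh exactly $w(X)+\gamma(X)$ by~\eqref{eq:legs}. Using Lemma~\ref{lem:loss}, we get
\begin{align*}
\Phi_h(S\cup X)&\ge u(A_0)+V_1(D_1)+V_2(D_2)-w(X)-\gamma(X)\\
&\ge\Phi_i(S)-w(X)-\bigl(\gamma(B\setminus D_1)+\gamma(B\setminus D_2)+\gamma(X)\bigr).
\end{align*}
The sets $B^+\setminus D_1$, $B^+\setminus D_2$ and $X$ partition $B^+$, and the other requests of $B$ have gain $0$. So the last bracket equals $\gamma(B)$.
\end{proof}

The two passes together give our first result.

\begin{theorem}
\label{thm:main}
The algorithm returns a feasible set of profit at least $\Gamma$, and $\Gamma\ge\lp/2$. Hence it is a $2$-approximation algorithm for {\imf}, and the integrality gap of \emph{(IMF-LP)} is at most $2$.
\end{theorem}
\begin{proof}
The top-down pass starts with $S=\emptyset$. Summing the inequality of Lemma~\ref{lem:block} over all blocks shows that the final set has profit at least $\Phi_k(\emptyset)-\Gamma$. By Lemma~\ref{lem:upper}, this equals $\Gamma$, and $2\Gamma\ge\lp$.
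\end{proof}

\subsubsection*{Running time}
The bottom-up pass uses Fact~\ref{fact:tu} four times per request. The top-down pass uses it at most $2(|B|+1)$ times for a block $B$. So there are $O(k)$ calls in all, each of which is a minimum cost flow computation. Every price is at most $2\Gamma\le2\sum_iw_i$, and the tie-breaking adds $2k$ bits. Thus all numbers have polynomial length, and the algorithm takes polynomial time. It does not need to solve (IMF-LP).

\subsection{Convex decomposition and other consequences}
\begin{corollary}
\label{cor:convex}
Let $0\le\delta\le1$, and let $x$ be a feasible solution of \emph{(IMF-LP)} whose nonzero entries are at least $\delta$. Then $x/(2-\delta)$ is a convex combination of incidence vectors of feasible sets. In particular, let $r\ge1$ and suppose that at most $rc_e$ requests use each edge $e$. Then there are nonnegative weights on the feasible sets, of total $2r-1$, that cover every request exactly once.
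\end{corollary}
\begin{proof}
Delete the requests with $x_i=0$. For any nonnegative integer profits $w$, Lemma~\ref{lem:upper} gives $\sum_iw_ix_i\le(2-\delta)\Gamma$, and Theorem~\ref{thm:main} gives a feasible set of profit at least $\Gamma$. The convex hull of the feasible sets is a rational down-closed polytope. If $x/(2-\delta)$ were outside it, some nonnegative integer vector $w$ would separate the two, which we have just excluded. For the second statement, take $x_i=\delta=1/r$ for all $i$.
\end{proof}

\paragraph{Arc capacities.}
Theorem~\ref{thm:main} also holds when requests are directed from $s_i$ to $t_i$ and every edge has a separate capacity in each direction. A leg then runs either upwards or downwards, and legs of opposite directions share no constraint. So Fact~\ref{fact:tu} holds for each direction separately. In Lemma~\ref{lem:exchange}, we use only the legs that have the direction of $L$. The rest of the proof is unchanged.

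\paragraph{Arbitrary demands.}
Suppose that requests have demands, and that the largest demand is at most the smallest capacity. Chekuri et al.~\cite{CMS} proved that the integrality gap of the natural relaxation is then at most $11.542$ times the worst-case gap for unit demands. By Theorem~\ref{thm:main}, this gap is at most $23.084$ on trees.

\subsection{How large can the integrality gap be?}
Take a star with three edges of capacity $1$, and a request of profit $1$ for each pair of leaves. Only one request can be routed, while $x_i=1/2$ is feasible and has value $3/2$. This standard example shows that the gap is at least $3/2$, even for {\card}. It also shows that Corollary~\ref{cor:convex} is tight for $r=2$, the case treated in~\cite{CJR}.

\section{The Card-IMF Problem}
\label{sec:card}
We now assume that all profits are $1$, and use the term $\sum_i\gamma_ix_i$ of Lemma~\ref{lem:upper} to go below $2$.

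\subsection{Preliminaries}
We prepare the tree as in Section~\ref{sec:pre} and compute an optimal extreme point $x$ of (IMF-LP). We select the requests with $x_i=1$, subtract their load from the capacities, and delete the requests with $x_i=0$. From now on $c_e$ denotes the reduced capacity.

Let $F$ be the set of remaining requests, and let $\Lambda=x(F)$. We may assume that $F\neq\emptyset$. An edge used by a request of $F$ has positive capacity, so each such request is feasible by itself. It suffices to find a feasible subset of $F$ of size at least $\frac{188}{375}\Lambda$.

The \emph{fractional load} of an edge $e$ is the sum of $x_i$ over the requests $i\in F$ that use $e$. The edge is \emph{tight} if this load equals $c_e$.

\subsection{Easy and hard requests}
We show that all but $4\Lambda$ of the requests have a leg with room to spare.

\begin{lemma}
\label{lem:easy}
There are a set $Y\subseteq F$ and a leg $K_i\in\{L_i^1,L_i^2\}$ for each $i\in Y$ such that:
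\begin{enumerate}
\item[(a)] the legs $K_i$ are pairwise edge-disjoint, and each of their edges has fractional load at most $\frac12$;
\item[(b)] $|F\setminus Y|+x(Y)\le4\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $x$ is an extreme point, there is a set $E^*$ of $|F|$ tight edges whose constraint rows, restricted to $F$, are linearly independent. Deleting $E^*$ breaks $T$ into $|F|+1$ \emph{pieces}. Contracting the pieces gives a tree with edge set $E^*$, and the \emph{degree} of a piece is its degree in this tree. For a piece $Q$, let
\[
\mu(Q)=\sum_{i\in F}x_i\,|\{s_i,t_i\}\cap Q|,\qquad\text{so that}\qquad\sum_Q\mu(Q)=2\Lambda .
\]
If $Q$ has degree $1$, then $\mu(Q)\ge1$. Indeed, the fractional load of its edge in $E^*$ is a positive integer, and every request using this edge has an end in $Q$.

Call a piece $Q$ \emph{light} if it has degree $2$, does not contain the root, and has $\mu(Q)\le\frac12$. Let $Q$ be light, let $e\in E^*$ be the edge just above it, and let $f\in E^*$ be the edge just below it. Let $p$ be the total value of the requests that use $f$ but not $e$, and let $p'$ be that of the requests that use $e$ but not $f$. All these requests have an end in $Q$, so $p+p'\le\frac12$. The rows of $e$ and $f$ differ, so $p+p'>0$. Finally, $p-p'=c_f-c_e$ is an integer. It follows that $p=p'>0$.

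We pick one request $i$ that uses $f$ but not $e$, and put it in $Y$. One of its ends is in $Q$ and the other is below $f$, so $a_i\in Q$. Let $K_i$ be its leg that does not contain $f$. The branch at $a_i$ containing $K_i$ does not contain $f$, and $f$ is the only edge that leaves $Q$ downwards. So this whole branch lies in $Q$. A request that uses an edge of $K_i$ has an end below that edge, and hence in $Q$. The fractional load of the edge is therefore at most $\mu(Q)\le\frac12$. Different light pieces give different requests and edge-disjoint legs. This proves (a).

Let $n_1$ be the number of pieces of degree $1$, and let $n_2$ be the number of pieces of degree $2$ with $\mu(Q)>\frac12$. At most $n_1-2$ pieces have degree $3$ or more. Every other piece is light or contains the root. Hence
\[
|F|+1\le n_1+(n_1-2)+n_2+|Y|+1 .
\]
Each request of $Y$ has an end in its own light piece. Therefore
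\[
|F\setminus Y|\le2n_1+n_2\le2\sum_{Q\text{ not light}}\mu(Q)\le2\bigl(2\Lambda-x(Y)\bigr),
\]
which implies (b).
\end{proof}

We call the requests in $Y$ \emph{easy}, and those in $F\setminus Y$ \emph{hard}. With unit profits, every gain is $0$ or $1$.

\begin{lemma}
\label{lem:surplus}
Run the algorithm of Section~\ref{sec:max} on a set $F'\subseteq F$, using the same rooted tree. Let $G$ be the set of requests with gain $1$. Then the output has at least $|G|$ requests, and
\[
2|G|\ge x(F')+x(G)+\tfrac12|G\cap Y| .
\]
\end{lemma}
\begin{proof}
Here $\Gamma=|G|$, so the first claim is Theorem~\ref{thm:main}. Give both legs of each $i\in F'$ the value $x_i$. By~\eqref{eq:legs}, this fractional packing has weight at least $x(F')+x(G)$.

Now raise the value of $K_i$ by $\frac12$ for every $i\in G\cap Y$. By Lemma~\ref{lem:easy}(a), the edges of $K_i$ still have load at most $1$, and so the value of $K_i$ is also at most $1$. These edges have capacity at least $1$, so we still have a fractional packing. Since $u(K_i)\ge\gamma_i=1$, its weight has grown by at least $\frac12|G\cap Y|$. By Fact~\ref{fact:tu} and Lemma~\ref{lem:upper}, the weight is at most $2|G|$.
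\end{proof}

\subsection{A 1.995-approximation algorithm for unit profits}
The algorithm has seven rounds. Let $F_1=F$. In round $j$ we do the following.
\begin{enumerate}
\item Run the algorithm of Section~\ref{sec:max} on $F_j$ and record its output.
\item Let $G_j$ be the set of requests with gain $1$, and let $H_j=G_j\setminus Y$ be the hard ones among them.
\item Put $F_{j+1}=F_j\setminus H_j$.
\end{enumerate}
Every round uses the same capacities. We return the largest of the seven outputs.

\begin{lemma}
\label{lem:rounds}
The largest output has at least $\frac{188}{375}\Lambda$ requests.
\end{lemma}
\begin{proof}
Write the size of the largest output as $(\Lambda+g)/2$. By Lemma~\ref{lem:surplus}, $2|G_j|\le\Lambda+g$ for all $j$. We have to show that $g\ge\Lambda/375$.

The sets $H_j$ are pairwise disjoint. Let $m_j=x(H_1\cup\cdots\cup H_j)$, with $m_0=0$. Then $x(F_j)=\Lambda-m_{j-1}$ and $x(G_j)\ge m_j-m_{j-1}$. So Lemma~\ref{lem:surplus} gives
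\begin{equation}
\label{eq:round}
2|G_j|\ge\Lambda-2m_{j-1}+m_j+\tfrac12|G_j\cap Y| .
\end{equation}
We use this inequality twice. First, it implies $m_j\le2m_{j-1}+g$, and hence
\begin{equation}
\label{eq:mass}
m_j\le(2^j-1)g .
\end{equation}
Second, it bounds $|G_j\cap Y|$ from above, and hence
\begin{equation}
\label{eq:count}
|H_j|=|G_j|-|G_j\cap Y|\ge2\Lambda-3|G_j|-4m_{j-1}+2m_j\ge\frac{\Lambda-3g}{2}-4m_{j-1}+2m_j .
\end{equation}
Thus, if $g$ is small, each round removes about $\Lambda/2$ hard requests of small total value. Lemma~\ref{lem:easy} limits how often this can happen. The set $F_8$ has value $\Lambda-m_7$, and each hard request in it has value less than $1$. So
\[
\sum_{j=1}^7|H_j|+(\Lambda-m_7)\le|F\setminus Y|+x(Y)\le4\Lambda .
\]
Substituting~\eqref{eq:count}, we get
\[
\frac{9\Lambda-21g}{2}-2\sum_{j=1}^6m_j+m_7\le4\Lambda .
\]
Since $m_7\ge m_6$, inequality~\eqref{eq:mass} now gives
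\[
\Lambda\le21g+4\sum_{j=1}^5m_j+2m_6\le\bigl(21+4(1+3+7+15+31)+2\cdot63\bigr)g=375g . \qedhere
\]
\end{proof}

\begin{theorem}
\label{thm:card}
For {\card}, a feasible set of size at least $\frac{188}{375}\lp$ can be found in polynomial time. Hence there is a $1.995$-approximation algorithm for {\card}, and the integrality gap of \emph{(IMF-LP)} for unit profits is less than $1.995$.
\end{theorem}
\begin{proof}
There are $\lp-\Lambda$ requests with $x_i=1$. By Lemma~\ref{lem:rounds}, at least $\frac{188}{375}\Lambda$ further requests fit into the capacity they leave. The total is at least $\frac{188}{375}\lp$.
\end{proof}

\subsubsection*{Running time}
An optimal extreme point of (IMF-LP) can be computed in polynomial time. Gaussian elimination gives $E^*$, and the proof of Lemma~\ref{lem:easy} then constructs $Y$. The remaining work consists of seven runs of the algorithm of Section~\ref{sec:max}.

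\section{Conclusion and Open Problems}
\label{sec:open}
We have shown that integer multicommodity flow on trees has a $2$-approximation algorithm for arbitrary profits, and that $2$ is not the best factor for unit profits. We have not determined the exact integrality gap. It now lies between $3/2$ and $2$ in general, and between $3/2$ and $1.995$ for unit profits.

The method of Section~\ref{sec:card} does not carry over directly to arbitrary profits. Lemma~\ref{lem:easy} bounds the number of hard requests, whereas the rounds would need a bound on their total profit. Also, Corollary~\ref{cor:convex} gives only a fractional partition, because the sets chosen by our algorithm depend on the profits. This leaves the following questions.
\begin{itemize}
\item Is the integrality gap of (IMF-LP) equal to $3/2$?
\item Does {\imf} have a $(2-\epsilon)$-approximation algorithm for some fixed $\epsilon>0$?
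\item For an integer $r$, can requests with load at most $rc_e$ on each edge always be split into $2r-1$ feasible sets?
\item Can prices be used directly for requests with arbitrary demands, so as to avoid the factor $11.542$?
\end{itemize}

\end{document}
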